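\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mthm*}{Main Theorem}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\tF}{\widetilde{\mathcal F}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\re}{Re}
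\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Cohomological dimension of the spaces of pencils on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the cohomological dimension of the moduli space of genus $g$ curves with a pencil of degree $k\le g+1$, and we bound that of the Hurwitz space of all smooth degree $k$ covers of the line. The proof sorts the degenerations in which branch points collide while the cover stays smooth, using a normal form for permutations as in the work of Visy and Bianchi. We deduce that the cohomology of $\cM_g$ in degree $4g-5-i$ is supported on curves of gonality at most $i+2$ and has dimension $O_i\big((i+1)^{2g}\big)$. In particular the growth of $H^{4g-6}(\cM_g;\QQ)$ discovered by Chan, Galatius and Payne is exactly exponential.
\end{abstract}

\maketitle

\section{Introduction}

Fix integers $g\ge2$ and $k\ge2$. A \emph{pencil} of degree $k$ on a smooth complex projective curve $X$ is a two-dimensional space of sections of a line bundle of degree $k$. Genus $g$ curves with such a pencil form a moduli stack $\cG_{g,k}$. It is projective over $\cM_g$, and its image is the locus of curves of gonality at most $k$. The pencils without base points form an open substack, the \emph{Hurwitz space} $\cH_{g,k}$, which parameterizes degree $k$ maps $X\to\PP^1$ up to automorphisms of $\PP^1$. Branch points are allowed to collide, as long as $X$ stays smooth. The stack $\cH_{g,k}$ is smooth of dimension $2g+2k-5$, and so is $\cG_{g,k}$ for $k\le g+1$, see \cite[Ch.~XXI, \S6]{ACG}.

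The study of the topology of these spaces goes back to Clebsch and Hurwitz, who proved that the space of simply branched covers is connected. That space is affine, so it has no cohomology above its complex dimension. This argument is lost once collisions are allowed: already $\cH_{3,3}$, the universal smooth plane quartic, contains complete curves.

Arbarello \cite{Arbarello} proposed to use pencils to study $\cM_g$ itself, through the \emph{Weierstrass flag}
$$
W_2\subset W_3\subset\dots\subset W_g=\cM_g,\qquad W_n=\{X: h^0(X,np)\ge2\text{ for some }p\in X\}.
$$
If the differences $W_n\setminus W_{n-1}$ were affine, this flag would control the cohomology of $\cM_g$ in high degrees. However, Arbarello and Mondello \cite{AM} showed that they are almost never affine.

\smallskip
By a \emph{local system} we mean one of finite-dimensional $\QQ$-vector spaces. The \emph{cohomological dimension} $\cd\cX$ of a stack $\cX$ is the largest $j$ such that $H^j(\cX;\LL)\ne0$ for some local system $\LL$. Harer \cite{Harer} proved that the mapping class group has virtual cohomological dimension $4g-5$, and Fullarton and Putman \cite{FP} proved that the level covers of $\cM_g$ have non-zero rational cohomology in that degree. Thus $\cd\cM_g=4g-5$.

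Here we solve the corresponding problem for the spaces of pencils, and give a bound for Hurwitz spaces. In both cases the excess over the complex dimension is bounded independently of the genus.

\begin{mthm*}
Let $g\ge2$ and $k\ge2$.
\begin{enumerate}[(1)]
\item We have $\cd\cH_{g,k}\le 2g+3k-7$. Equality holds for $k=2$, and for $k=3$ if $g\notin\{2,4,6\}$.
\item If $k\le g+1$, then $\cd\cG_{g,k}=2g+4k-9$.
\end{enumerate}
\end{mthm*}

\begin{rem}
Some special cases were known.
\begin{itemize}
\item For $k=2$ both spaces are the hyperelliptic locus, which is affine of dimension $2g-1$.
\item For $g\ge5$ the space $\cH_{g,3}$ is the trigonal locus. Zheng \cite{Zheng} computed its rational cohomology for $g=5$, and the last non-zero group is in degree $12=2g+2$.
\item For $g=2k-2$ the map $\cG_{g,k}\to\cM_g$ is generically finite, and the number in (2) is Harer's $4g-5$.
\end{itemize}
We do not determine when equality holds in (1) for $k\ge4$.
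\end{rem}

The same argument shows that the Weierstrass flag does control the high-degree cohomology of $\cM_g$, although its strata are not affine.

\begin{thm}\label{thm:Mg}
Let $g\ge2$ and $i\ge0$, and let $\LL$ be a local system on $\cM_g$.
\begin{enumerate}[(a)]
\item Every class in $H^{4g-5-i}(\cM_g;\LL)$ restricts to zero on $\cM_g\setminus W_{i+2}$, and hence on the locus of curves of gonality greater than $i+2$.
\item There is a constant $C_i$, depending only on $i$, such that
$$
\dim H^{4g-5-i}(\cM_g;\LL)\le C_i\,(i+1)^{2g}\,\rk\LL .
$$
\end{enumerate}
\end{thm}

For $i=0$ the bound in (b) also follows from Broaddus's theorem \cite{Broaddus} that the Steinberg module is cyclic. Church, Farb and Putman \cite{CFP} conjectured that $H^{4g-5-i}(\cM_g;\QQ)=0$ for $g\gg i$. Chan, Galatius and Payne \cite[Thm.~1.1]{CGP} disproved this: $H^{4g-6}(\cM_g;\QQ)$ is non-zero for $g=3$, $g=5$ and $g\ge7$, and its dimension exceeds $1.32^g$ for large $g$. Payne and Willwacher \cite{PW} obtained exponential lower bounds for many further values of $i$. The total dimension of the cohomology grows faster than any exponential \cite{HZ}, and we know of no earlier exponential upper bound for any $i\ge1$. Theorem~\ref{thm:Mg} shows that in all these cases the growth is exactly exponential. For instance, for large $g$,
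$$
1.32^g\le\dim H^{4g-6}(\cM_g;\QQ)\le C_1\,4^g .
$$

Our main tool is the decomposition of Fox and Neuwirth \cite{FN}, which sorts points of $\CC$ by their real parts. When branch points collide, it produces cells whose dimension is too small for our purposes. We group each such degenerate cell with one preferred way of pulling the colliding points apart, and show that every resulting group has no compactly supported cohomology.

The combinatorics of this step is not new. The normal form for permutations that we use was applied to homology computations by Visy \cite{Visy}. Bianchi \cite{BianchiPMQ,BianchiModuli} identified spaces of smooth covers of the plane with Hurwitz spaces for a partial multiplication on the symmetric group, and proved a Koszul property for it. Our Proposition~\ref{prop:plane} is a geometric form of that property, for which we give a direct proof. Ellenberg, Tran and Westerland \cite{ETW} used Fox--Neuwirth cells to bound Betti numbers of Hurwitz spaces without collisions. What we add is the passage to covers of $\PP^1$, to pencils with base points, and to the Weierstrass flag.

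\begin{rem}
By Poincar\'e duality, the bound in (1) says that $H^j_c(\cH_{g,k};\LL)=0$ for $j<2g+k-3$. Taking $j=0,1$ shows that every connected finite \'etale cover of $\cH_{g,k}$ has exactly one end. More generally, the reduced rational cohomology in degree $j$ of the boundary complex of a normal crossing compactification is the weight zero part of $H_c^{j+1}$, see \cite[\S5]{CGP}. For these covers it therefore vanishes when $j<2g+k-4$.
\end{rem}

\section{Spaces of double covers}

We begin with the classical case $k=2$, and prove it without using affineness. The argument has three steps, Claims~\ref{claim:A}, \ref{claim:B} and~\ref{claim:C}. Only the first one depends on the assumption $k=2$, so we set up the notation and prove the other two for all $k$.

All stacks are separated Deligne--Mumford stacks over $\CC$, taken with the analytic topology, and locally closed substacks are reduced. Since the coefficients are rational, Poincar\'e duality and transfer for finite coverings hold as they do for manifolds. We write $\LL$ also for the pullbacks of a local system $\LL$. If $\cX$ has a finite filtration by closed subsets with successive differences $Z_a$, then the long exact sequences of compactly supported cohomology give
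\begin{equation}\label{eq:filt}
\dim H^j_c(\cX;\LL)\le\sum_a\dim H^j_c(Z_a;\LL).
\end{equation}

Let $\cF_{g,k}$ be the stack of degree $k$ maps $f\colon X\to\PP^1$, with $X$ smooth and connected of genus $g$. Thus $\cH_{g,k}=[\cF_{g,k}/\PGL_2]$. For a partition $\mu$ of $k$ with $\ell(\mu)$ parts, let $\cF_\mu\subset\cF_{g,k}$ be the locus where the orders of the poles of $f$ are given by $\mu$. By the Riemann--Hurwitz formula, the finite branch divisor
$$
\br(f)=\sum_{z\in\CC}\big(k-\#f^{-1}(z)\big)\,[z]
$$
of $f\in\cF_\mu$ has degree
\begin{equation}\label{eq:b}
b(\mu)=2g-2+k+\ell(\mu).
\end{equation}
It defines a continuous map $\br\colon\cF_\mu\to\operatorname{Sym}^{b(\mu)}\CC$.

Let $\beta=(b_1,\dots,b_q)$ be a composition of an integer $b\ge1$ into $q$ positive parts. It divides $\{1,\dots,b\}$ into $q$ consecutive \emph{blocks}. Let $S_\beta\subset\operatorname{Sym}^b\CC$ be the set of divisors supported on exactly $q$ vertical lines, with degree $b_a$ on the $a$-th line from the left. Coordinates on $S_\beta$ are the real parts $x_1<\dots<x_q$ of the lines and the imaginary parts $y_1,\dots,y_b$ of the points, where
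$$
y_s\le y_{s+1}\quad\text{whenever $s$ and $s+1$ lie in the same block.}
$$
The divisors supported on at most $q$ vertical lines form a closed set. Each $S_\beta$ is open and closed in the set of divisors supported on exactly $q$ lines. So \eqref{eq:filt} applies to the decomposition into the $S_\beta$, and to its preimage under any continuous map.

\begin{thm}[classical]\label{thm:double}
For every local system $\LL$ on $\cH_{g,2}$, we have $H^j_c(\cH_{g,2};\LL)=0$ for $j<2g-1$.
\end{thm}

\begin{proof}
We first keep the poles fixed.

\begin{claim}\label{claim:A}
For $k=2$, every $\mu$ and every local system $\LL$ on $\cF_\mu$, we have $H^j_c(\cF_\mu;\LL)=0$ for $j\le b(\mu)$.
\end{claim}

A smooth double cover is determined by its branch divisor, which is reduced. So the coarse space of $\cF_\mu$ is the space of reduced divisors of degree $b=b(\mu)$ in $\CC$, and $\LL$ pushes forward to a local system on it. The reduced divisors in $S_\beta$ form an open cell of dimension $b+q>b$. The claim follows from~\eqref{eq:filt}.

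\begin{claim}\label{claim:B}
Let $k\ge2$ be arbitrary, and let $\LL$ be a local system on $\cF_{g,k}$. If $H^j_c(\cF_\mu;\LL)=0$ for all $\mu$ and all $j\le b(\mu)$, then $H^j_c(\cF_{g,k};\LL)=0$ for $j\le 2g+k-1$.
\end{claim}

The maps with at most $\ell$ distinct poles form a closed set. Among those with exactly $\ell$ distinct poles, each $\cF_\mu$ is open and closed. Since $b(\mu)\ge2g+k-1$ by \eqref{eq:b}, we can apply \eqref{eq:filt} again.

It remains to divide by the automorphisms of the target. For later use we also treat the group $\Aff$ of affine automorphisms of $\CC$.

\begin{claim}\label{claim:C}
Let $G$ be $\PGL_2$ or $\Aff$, let $\pi\colon\cP\to\cB$ be a $G$-torsor, and let $\LL$ be a local system on $\cB$. Then
$$
\dim H^j_c(\cB;\LL)\le\sum_{s\le j+3}\dim H^s_c(\cP;\LL).
$$
\end{claim}

As a manifold, $G$ is $\mathrm{SO}(3)\times\RR^3$ or $S^1\times\RR^3$. So $H^*_c(G;\QQ)$ is one-dimensional in degree $3$ and in one more degree $r$, equal to $6$ or $4$ respectively, and is zero otherwise. The sheaves $R^s\pi_!\QQ$ are constant because $G$ is connected. The Leray spectral sequence thus gives exact sequences
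$$
H_c^{j-r+2}(\cB;\LL)\longrightarrow H^j_c(\cB;\LL)\longrightarrow H_c^{j+3}(\cP;\LL),
$$
and the claim follows by induction on $j$.

Claims~\ref{claim:A} and~\ref{claim:B} give $H^j_c(\cF_{g,2};\LL)=0$ for $j\le2g+1$. Claim~\ref{claim:C} then gives $H^j_c(\cH_{g,2};\LL)=0$ for $j\le 2g-2$.
\end{proof}

\section{Spaces of general covers}

For $k\ge3$ the proof of Claim~\ref{claim:A} breaks down. Up to $k-1$ branch points can collide while the cover stays smooth, so that there are cells of dimension much smaller than $b$. The statement nevertheless remains true, and we prove it together with a bound on the remaining groups. Put $c_k=(k-1)^{k-2}/(k-2)!$.

\begin{prop}\label{prop:plane}
Let $\mu$ be a partition of $k\ge2$, let $b=b(\mu)$, and let $\LL$ be a local system on $\cF_\mu$. Then $H^j_c(\cF_\mu;\LL)=0$ for $j\le b$, and for $q\ge1$
$$
\dim H_c^{b+q}(\cF_\mu;\LL)\le\binom{b-1}{q-1}\,c_k^{\,q}\,(k-1)^b\,\rk\LL .
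$$
\end{prop}

The proof needs a criterion for the convergence of covers, and a preferred way to undo a collision. We start with the former.

A \emph{labeling} of $f\in\cF_\mu$ is a numbering by $1,\dots,k$ of the sheets of $f$ over a half-plane $\im z\ll0$. Labeled covers form a finite covering $\tF_\mu\to\cF_\mu$. They have no automorphisms, so $\tF_\mu$ is an ordinary analytic space.

\begin{lm}\label{lm:converge}
Let $f$ and $f_1,f_2,\dots$ be points of $\tF_\mu$ with $\br(f_\nu)\to\br(f)$. Let $\Delta_1,\dots,\Delta_m$ be disjoint closed discs centered at the points $z_1,\dots,z_m$ of $\br(f)$. Then $f_\nu\to f$ if and only if, for all large $\nu$, the labeled covers $f_\nu$ and $f$ are isomorphic over $\CC\setminus\bigcup\Delta_a$.
\end{lm}

\begin{proof}
In a small deformation of $f$ within $\tF_\mu$, the part over $\CC\setminus\bigcup\Delta_a$ is a family of unramified covers, and so it is constant. This proves one direction.

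Conversely, suppose that the isomorphisms are given; they extend over $\infty$. For large $\nu$, the surface $f_\nu^{-1}(\Delta_a)$ has as many boundary circles as $f^{-1}(\Delta_a)$. By the Riemann--Hurwitz formula it also has the same Euler characteristic. Since $f^{-1}(\Delta_a)$ is a union of discs, so is $f_\nu^{-1}(\Delta_a)$.

Consider one of these discs, of degree $e$ over $\Delta_a$. Attaching the connected $e$-sheeted cover of $\CC\setminus\Delta_a$ turns it into a polynomial map $\CC\to\CC$, which we write as
$$
P_\nu(u)=z_a+u^e+\alpha_2u^{e-2}+\dots+\alpha_e .
$$
The corresponding disc of $f$ gives $z_a+u^e$. The identification of the two boundary circles extends to an isomorphism of the two polynomial covers outside $\Delta_a$. After multiplying $u$ by an $e$-th root of unity, we can assume that this isomorphism is tangent to the identity at infinity.

The critical values of $P_\nu-z_a$ tend to $0$. They depend on $(\alpha_2,\dots,\alpha_e)$ in a weighted homogeneous way, and they all vanish only for the polynomial $u^e$. Hence all the coefficients $\alpha$ tend to $0$.

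On the other hand, for all sufficiently small values of the coefficients, we can cut these discs out of $f$ and glue in the polynomials, using the identifications tangent to the identity at infinity. This gives a holomorphic family of labeled covers with central member $f$. We have shown that $f_\nu$ is a member of this family, with parameters tending to $0$. Thus $f_\nu\to f$.
\end{proof}

We now translate this into permutations. For $\sigma$ in the symmetric group $\mathfrak S_k$, let $|\sigma|$ be $k$ minus the number of cycles of $\sigma$, counting fixed points as cycles. Order the distinct points $z_1,\dots,z_m$ of a divisor $D=\sum d_a[z_a]$ by real part, and then by imaginary part. For small $\varepsilon>0$, consider the loop that comes from far below along the line $\re z=\re z_a+\varepsilon$, goes once counterclockwise around $z_a$, and returns the same way. Let $\sigma_a$ be the monodromy along this loop. By the Riemann existence theorem, the points of $\tF_\mu$ over $D$ correspond bijectively to the tuples $(\sigma_1,\dots,\sigma_m)$ such that
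\begin{equation}\label{eq:tuple}
\begin{gathered}
|\sigma_a|=d_a\text{ for all }a,\qquad \sigma_1\cdots\sigma_m\text{ has cycle type }\mu,\\
\langle\sigma_1,\dots,\sigma_m\rangle\text{ is transitive.}
\end{gathered}
\end{equation}

Suppose that $\br(f_\nu)\to\br(f)$ within a single set $S_\beta$. The branch points of $f_\nu$ that approach $z_a$ are then consecutive points of one vertical line, and Lemma~\ref{lm:converge} says the following.
\begin{itemize}
\item[$(*)$] We have $f_\nu\to f$ if and only if, for large $\nu$, each permutation $\sigma_a$ of $f$ is the ordered product of the permutations of $f_\nu$ at the points approaching $z_a$.
\end{itemize}

Next we choose the preferred way to undo a collision. The \emph{height} of a transposition is the larger of the two numbers that it moves. A factorization $\sigma=t_1\cdots t_r$ into transpositions is \emph{minimal} if $r=|\sigma|$. We view the $t_s$ as the edges of a graph with vertices $1,\dots,k$. The following lemma is well known, compare \cite{Visy,BianchiPMQ}.

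\begin{lm}\label{lm:normal}
Let $\sigma\in\mathfrak S_k$.
\begin{enumerate}[(i)]
\item A factorization of $\sigma$ is minimal if and only if its graph is a forest. In that case the components of the forest are the orbits of $\sigma$.
\item There is a unique factorization of $\sigma$ with strictly increasing heights, called its \emph{normal form}. It is minimal.
\item The sequence of heights of any other minimal factorization of $\sigma$ is lexicographically greater than that of the normal form.
\end{enumerate}
\end{lm}

\begin{proof}
Multiplication by a transposition joins two cycles if its entries lie in different cycles, and splits a cycle otherwise. A factorization is minimal exactly when every step is a join. This gives (i), by induction on the length.

If the heights strictly increase, then the upper end of each edge lies on no earlier edge, so the graph is a forest. By (i), the last height is then the largest number $h$ moved by $\sigma$. The product of the other factors fixes $h$, so the last factor must exchange $h$ and $\sigma^{-1}(h)$. Multiplying $\sigma$ on the right by this transposition gives a permutation that moves only numbers smaller than $h$. Induction on $h$ now proves both existence and uniqueness in (ii).

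Let $h_1<\dots<h_r$ be the heights of the normal form. In each tree of its forest, all vertices but one are upper ends of edges, and the exception must be the smallest vertex. So the $h_s$ are exactly the numbers that are not the smallest in their $\sigma$-orbit. It follows that any forest whose components are the orbits of $\sigma$ has at most $s-1$ edges inside $\{1,\dots,h_s-1\}$. Hence, if a minimal factorization begins with heights $h_1,\dots,h_{s-1}$, its next height is at least $h_s$. If all of its heights agree with the $h_s$, it is the normal form by (ii). This proves (iii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:plane}]
By transfer, it is enough to prove the statement for $\tF_\mu$. Fix a composition $\beta$ of $b$ with $q$ parts, and let $Z_\beta\subset\tF_\mu$ be the preimage of $S_\beta$.

For $f\in Z_\beta$ with monodromy $(\sigma_1,\dots,\sigma_m)$, write the normal forms of $\sigma_1,\dots,\sigma_m$ one after another. The result is a sequence $w(f)$ of $b$ transpositions, which we call the \emph{word} of $f$. For each word $w=(t_1,\dots,t_b)$ that occurs, let $Z_{\beta,w}$ be the set of $f\in Z_\beta$ with $w(f)=w$.

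\medskip
\underline{Step 1: the sets $Z_{\beta,w}$ are the differences of a closed filtration of $Z_\beta$.}
Let $f_\nu\in Z_{\beta,w}$ converge to $f\in Z_\beta$, with $\br(f)=\sum d_a[z_a]$. Cut $w$ into consecutive segments of lengths $d_1,\dots,d_m$. By $(*)$, the product of the $a$-th segment is the permutation $\sigma_a$ of $f$. Since $|\sigma_a|=d_a$, this segment is a minimal factorization.

The word $w(f)$ is obtained by replacing each segment with the normal form of its product. By Lemma~\ref{lm:normal}(iii), either $w(f)=w$, or the sequence of heights of $w(f)$ is lexicographically smaller than that of $w$. Order the words lexicographically by their heights, breaking ties arbitrarily. Then $\bigcup_{w'\le w}Z_{\beta,w'}$ is closed in $Z_\beta$ for every $w$.

\medskip
\underline{Step 2: the shape of $Z_{\beta,w}$.}
Call an index $s$ an \emph{ascent} if $s$ and $s+1$ lie in the same block and $t_{s+1}$ has strictly greater height than $t_s$. Let $S_{\beta,w}\subset S_\beta$ be the subset on which, within each block, $y_s=y_{s+1}$ is allowed only when $s$ is an ascent. We show that
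$$
\br\colon Z_{\beta,w}\longrightarrow S_{\beta,w}
$$
is a homeomorphism.

The image lies in $S_{\beta,w}$, because heights strictly increase within a normal form. Conversely, let $D=\sum d_a[z_a]$ be a point of $S_{\beta,w}$, and cut $w$ into segments of lengths $d_a$. Each segment has strictly increasing heights. So it is the normal form of its product $\sigma_a$, and $|\sigma_a|=d_a$. The other two conditions in \eqref{eq:tuple} depend only on $w$: by Lemma~\ref{lm:normal}(i), they say that $t_1\cdots t_b$ has cycle type $\mu$ and that the graph of $w$ is connected. They hold because $w$ occurs. Thus exactly one point of $Z_{\beta,w}$ lies over $D$.

Finally, if $D_\nu\to D$ in $S_{\beta,w}$, then for large $\nu$ the segments for $D_\nu$ subdivide those for $D$. By $(*)$ the corresponding covers converge, so the inverse map is continuous.

\medskip
\underline{Step 3: counting.}
Within each block, take the first $y_s$ and the successive differences as coordinates. This shows that
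$$
S_{\beta,w}\cong[0,\infty)^A\times\RR^{\,b+q-A},
$$
where $A$ is the number of ascents. This space is contractible, so $\LL$ is trivial on it. A closed half-line has no compactly supported cohomology, so $H^*_c(Z_{\beta,w};\LL)=0$ if $A>0$. If $A=0$, the cohomology has dimension $\rk\LL$ and lies in degree $b+q$. By \eqref{eq:filt}, this proves the vanishing. It also bounds $\dim H_c^{b+q}$ by $\rk\LL$ times the number of pairs $(\beta,w)$ with $q$ blocks and no ascent.

There are $\binom{b-1}{q-1}$ choices of $\beta$, and there are $h-1$ transpositions of height $h$. So the number of ways to fill a block of length $r$ with weakly decreasing heights is
$$
\sum_{e_1+\dots+e_{k-1}=r}\ \prod_{s=1}^{k-1}s^{e_s}\ \le\ (k-1)^r\prod_{s=1}^{k-2}\Big(1-\frac{s}{k-1}\Big)^{-1}=c_k\,(k-1)^r .
$$
Multiplying over the $q$ blocks gives the stated bound.
\end{proof}

Proposition~\ref{prop:plane} and Claims~\ref{claim:B} and~\ref{claim:C} now show that, for every $k\ge2$ and every local system $\LL$ on $\cH_{g,k}$,
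\begin{equation}\label{eq:hurwitz}
H^j_c(\cH_{g,k};\LL)=0\qquad\text{for }j<2g+k-3 .
\end{equation}

\section{Spaces of pencils and the Weierstrass flag}

We now allow base points. For $2\le m\le d$, let $\cG^{m}\subset\cG_{g,d}$ be the locus of pencils whose base divisor has degree $d-m$. These loci cover $\cG_{g,d}$, and each union $\cG^{\le n}=\bigcup_{m\le n}\cG^m$ is closed.

\begin{lm}\label{lm:base}
For every local system $\LL$ on $\cG^m$, we have $H^j_c(\cG^m;\LL)=0$ for $j<2g+m-3$. Moreover,
$$
H_c^{2g+m-3}(\cG^m;\QQ)\cong H_c^{2g+m-3}(\cH_{g,m};\QQ).
$$
\end{lm}

\begin{proof}
Over $\cG^m$ the base scheme of the pencil has constant length, so it is a relative divisor. Splitting it off identifies $\cG^m$ with the relative $(d-m)$-th symmetric power of the universal curve over $\cH_{g,m}$. The projection $\pi\colon\cG^m\to\cH_{g,m}$ is smooth and proper with connected fibers. So the sheaves $R^s\pi_*\LL$ are local systems, and $\pi_*\QQ=\QQ$. Both statements follow from \eqref{eq:hurwitz} and the Leray spectral sequence.
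\end{proof}

To return from pencils to curves we use the following standard fact. Note that $W_2$ is the hyperelliptic locus, which is smooth.

\begin{lm}\label{lm:inject}
Let $\cB$ be $\cM_g$ or $W_2$, and let $\cX\to\cB$ be a surjective projective morphism. Then $H^j_c(\cB;\LL)\to H^j_c(\cX;\LL)$ is injective for every $j$ and every local system $\LL$ on $\cB$.
\end{lm}

\begin{proof}
Adding a level $3$ structure gives a finite \'etale cover $B\to\cB$ by a smooth quasi-projective variety. Over each component of $B$, choose a closed subvariety of $\cX\times_\cB B$ that is generically finite and surjective over that component, and resolve its singularities. Let $V$ be the disjoint union of these resolutions. Pullback along $V\to B$ followed by the Gysin map is multiplication by a positive degree on each component. Hence $H^j_c(\cB;\LL)\to H^j_c(V;\LL)$ is injective. This map factors through $H^j_c(\cX;\LL)$.
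\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Mg}]
Put $n=i+2$ and $j=2g+n-3$. By Poincar\'e duality, $H^{4g-5-i}(\cM_g;\LL)$ is dual to $H^j_c(\cM_g;\LL^\vee)$. We work with the latter group, and rename $\LL^\vee$ as $\LL$.

Choose $d\ge\max(g+1,n)$. Let $\cY\subset\cG_{g,d}\times_{\cM_g}\cM_{g,1}$ be the closed substack of pencils together with a point $p$ such that the divisor $dp$ is a member of the pencil. It is projective over $\cM_g$, and surjective by the Riemann--Roch theorem. Let $\cY^m$ and $\cY^{\le n}$ be the preimages of $\cG^m$ and $\cG^{\le n}$ in $\cY$. The image of $\cY^{\le n}$ in $\cM_g$ is $W_n$.

At a point of $\cY^m$ the base divisor is $(d-m)p$. The moving part is given by a function whose only pole is at $p$ and has order $m$, and this function is unique up to $\Aff$. Thus $\cY^m=[\cF_{(m)}/\Aff]$, where $\cF_{(m)}\subset\cF_{g,m}$ corresponds to the partition with one part, for which $b=2g+m-1$. Proposition~\ref{prop:plane} and Claim~\ref{claim:C} give
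\begin{equation}\label{eq:stratum}
\dim H^j_c(\cY^m;\LL)\le\rk\LL\sum_{q=1}^{n-m+1}\binom{2g+m-2}{q-1}\,c_m^{\,q}\,(m-1)^{2g+m-1}.
\end{equation}
For $m>n$ the sum is empty, so $H^j_c(\cY\setminus\cY^{\le n};\LL)=0$ by \eqref{eq:filt}. Together with Lemma~\ref{lm:inject}, this shows that both maps
\begin{equation}\label{eq:chain}
H^j_c(\cM_g;\LL)\longrightarrow H^j_c(\cY;\LL)\longrightarrow H^j_c(\cY^{\le n};\LL)
\end{equation}
are injective. Their composition factors through $H^j_c(W_n;\LL)$. Therefore
\begin{equation}\label{eq:lefschetz}
H_c^{2g+n-3}(\cM_g;\LL)\longrightarrow H_c^{2g+n-3}(W_n;\LL)\quad\text{is injective.}
\end{equation}
Equivalently, $H^j_c(\cM_g\setminus W_n;\LL)\to H^j_c(\cM_g;\LL)$ is zero. The dual of this statement is (a).

By \eqref{eq:chain} and \eqref{eq:filt}, the dimension of $H^j_c(\cM_g;\LL)$ is at most the sum of the right-hand sides of \eqref{eq:stratum} over $2\le m\le n$. The term with $m=n$ is $\rk\LL\cdot c_n(n-1)^{2g+n-1}$. Each term with $m<n$ is $\rk\LL\cdot(m-1)^{2g}$ times a polynomial in $g$ that depends only on $m$ and $n$. Since $n-1=i+1$, this proves (b).
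\end{proof}

\begin{proof}[Proof of Main Theorem]
The upper bounds follow from the vanishing statements above, and the lower bounds come from $\cM_g$.

\medskip
\underline{Upper bounds.}
The stack $\cH_{g,k}$ is smooth of real dimension $4g+4k-10$. So \eqref{eq:hurwitz} and Poincar\'e duality give $\cd\cH_{g,k}\le2g+3k-7$.

Lemma~\ref{lm:base} with $d=k$, together with \eqref{eq:filt}, gives $H^j_c(\cG_{g,k};\LL)=0$ for $j<2g-1$. For $k\le g+1$ the stack $\cG_{g,k}$ is smooth of the same dimension as $\cH_{g,k}$, and so $\cd\cG_{g,k}\le2g+4k-9$.

\medskip
\underline{Lower bound for $\cG_{g,k}$.}
By \cite{FP}, a level cover of $\cM_g$ has non-zero rational cohomology in degree $4g-5$. Let $\LL$ be the direct image of the constant sheaf under this covering. Then $H_c^{2g-1}(\cM_g;\LL)\ne0$.

By \eqref{eq:lefschetz} with $n=2$, this group injects into $H_c^{2g-1}(W_2;\LL)$. Every hyperelliptic curve has a pencil of degree $k$, obtained by adding base points. So by Lemma~\ref{lm:inject}, the group injects further into $H_c^{2g-1}(\cG_{g,k}\times_{\cM_g}W_2;\LL)$. This injection factors through $H_c^{2g-1}(\cG_{g,k};\LL)$, which is therefore non-zero. By duality, $\cd\cG_{g,k}\ge2g+4k-9$. This proves (2). Since $\cH_{g,2}=\cG_{g,2}$, it also proves equality in (1) for $k=2$.

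\medskip
\underline{Lower bound for $\cH_{g,3}$.}
Take $d=g+1$, so that $\cG_{g,d}\to\cM_g$ is surjective. By Lemmas~\ref{lm:base} and~\ref{lm:inject}, the map
$$
H_c^{2g}(\cM_g;\QQ)\longrightarrow H_c^{2g}(\cG^{\le3};\QQ)
$$
is injective. Its composition with the restriction to $\cG^2$ factors through $H_c^{2g}(W_2;\QQ)$. This group is dual to $H^{2g-2}(W_2;\QQ)$, and so it is zero: it is a classical consequence of \cite{Arnold} that the hyperelliptic locus has the rational cohomology of a point. Hence the image of $H_c^{2g}(\cM_g;\QQ)$ lies in the image of $H_c^{2g}(\cG^3;\QQ)\cong H_c^{2g}(\cH_{g,3};\QQ)$. Dualizing, we obtain
$$
\dim H^{2g+2}(\cH_{g,3};\QQ)\ \ge\ \dim H^{4g-6}(\cM_g;\QQ).
$$
By \cite[Thm.~1.1]{CGP}, the right-hand side is positive for $g\notin\{2,4,6\}$. Thus $\cd\cH_{g,3}=2g+2$ for these $g$.
\end{proof}

\end{document}
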